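\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Exponential mixing by quasi-periodic flows]{Exponential mixing by smooth quasi-periodic incompressible flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth incompressible flows that are quasi-periodic in time, with two frequencies, and mix all $H^1$ data exponentially fast. They exist on the two-dimensional torus and on every closed connected manifold of dimension at least two. First, we show that every smooth steady or time-periodic incompressible flow becomes such a mixer after an arbitrarily small modulation by finitely many fixed modes. The second frequency is any prescribed Diophantine number, and the mixing estimate holds with the same constants for all phases and all starting times. Second, on flat tori the estimate is also uniform in the diffusivity $\kappa$, and the dissipation time has the optimal order $|\log\kappa|$. As a consequence, geometric mixing scales decay and interfaces grow exponentially.

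The proof rests on a mixing functional that is nearly submultiplicative on average when two long pieces of flow are joined by a single slightly perturbed step. The perturbations can decay so fast that they sum to a smooth function of the phase. The time-periodic problem in two dimensions remains open.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting and motivation}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. The main example is $M=\T^2$, where $\T:=\R/\Z$. A passive scalar carried by a divergence-free field $u$ solves
\begin{align}\label{eq:main}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,\qquad \kappa\ge0 .
\end{align}
The mean of $\theta$ is conserved, and we always take it to be zero. Mixing is measured by the decay of $\|\theta(t)\|_{H^{-1}}$.

Steady Hamiltonian flows in the plane mix slowly, and only along their streamlines. Hu, Li and Zhang \cite{HLZ} proved that, in regions of nondegenerate shear, the functional and geometric mixing scales are of order $t^{-1}$ and curves grow at most linearly. Among their open problems is the behavior of these three quantities for time-dependent fields.

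For a Lipschitz field the fastest possible rate is exponential. On $\T^2$, the fields known to attain this rate for all data are of two kinds. Some are periodic in time but not $C^1$ in space. The others are smooth in space, but are realizations of a random process that keeps injecting fresh randomness. It is a well-known open problem whether a smooth field with a simple time dependence, ideally a periodic one, can do the same. The difficulty is that a smooth flow must fold as it stretches. A fold can turn an expanding direction into a contracting one, and this can create islands which never mix.

We show that one additional frequency overcomes this difficulty.

\medskip
\paragraph{\textbf{Notation.}}
The volume of $M$ is normalized to one, and $|\Omega|$ is the volume of a set. We write $L^2_0$ for the real mean-zero functions in $L^2(M)$, and $\|g\|_{H^s}:=\|(1-\Delta)^{s/2}g\|_{L^2}$. Operators act on mean-zero functions. Unlabelled norms are $L^2$ norms or $L^2$ operator norms, and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. For a volume-preserving diffeomorphism $F$, we set $U_Fg:=g\circ F^{-1}$. The positive constants $c,C$ may change from line to line.

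\subsection{Main results}

We fix a background flow, a finite set of stirring modes and a frequency, subject to the following assumptions.
\begin{itemize}
\item[\textbf{(A1)}] $V(t,x)$ is smooth, divergence-free and $1$-periodic in $t$. It may be steady, or zero.
\item[\textbf{(A2)}] $X_1,\dots,X_q$ are smooth divergence-free fields such that, for every $x\in M$ and $v\in T_xM\setminus\{0\}$, the vectors $(X_m(x),\nabla_vX_m(x))$, $1\le m\le q$, span $T_xM\oplus T_xM$.
\item[\textbf{(A3)}] $\alpha\in\R$ is Diophantine: there are $c,\tau>0$ with $\dist(n\alpha,\Z)\ge cn^{-\tau}$ for all $n\ge1$.
\end{itemize}
Modes satisfying (A2) exist on every $M$. On $\T^2$, sinusoidal shears in three directions suffice (see Section~\ref{sec:examples}). For $a\in C^\infty(\T^2;\R^q)$ and a phase $\varphi\in\T$, we consider the quasi-periodic field
\begin{align}\label{eq:field}
u^\varphi(t,x):=V(t,x)+\sum_{m=1}^q a_m(t,\varphi+\alpha t)\,X_m(x).
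\end{align}

Our first result concerns pure transport.

\begin{theorem}\label{thm:mix}
Assume (A1)--(A3), and let $\varepsilon>0$ and $r\in\mathbb N$. Then there exist $a\in C^\infty(\T^2;\R^q)$ and $C,\gamma>0$ such that, for every $\varphi\in\T$,
\begin{align}\label{eq:small}
\|u^\varphi-V\|_{C^r(\R\times M)}\le\varepsilon,
\end{align}
and every mean-zero solution of \eqref{eq:main} with $u=u^\varphi$ and $\kappa=0$ satisfies
\begin{align}\label{eq:mix}
\|\theta(t)\|_{H^{-1}}\le Ce^{-\gamma(t-s)}\|\theta(s)\|_{H^1}\quad\text{for all } s\le t .
\end{align}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] Exponential decay is optimal, since $\|\theta\|^2\le\|\theta\|_{H^{-1}}\|\theta\|_{H^1}$ and the $H^1$ norm grows at most exponentially.
\item[(ii)] We find $a$ by the probabilistic method, so it is not explicit. The conclusion is deterministic: there are no exceptional phases or starting times.
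\item[(iii)] The smallness in \eqref{eq:small} concerns the velocity as a function of $(t,x)$. The derivatives of $a$ transverse to the direction $(1,\alpha)$ may be large. There is thus no conflict with the persistence of KAM tori.
\end{itemize}
\end{remark}

Our second result includes diffusion.

\begin{theorem}\label{thm:diff}
Let $M=\T^d$ with the flat metric. Then $a,C,\gamma$ in Theorem~\ref{thm:mix} can be chosen so that \eqref{eq:mix} holds for all $\kappa\in[0,1]$ and all $\varphi\in\T$. Moreover, for $\kappa\in(0,1]$,
\begin{align}\label{eq:ed}
\|\theta(t)\|\le C\kappa^{-1}e^{-\gamma(t-s)}\|\theta(s)\|\quad\text{for all } s\le t .
\end{align}
\end{theorem}

\begin{remark}
By \eqref{eq:ed}, the $L^2$ norm is halved on every time interval of length $C(1+|\log\kappa|)$. This order is optimal, by \eqref{eq:energy} below with $\kappa'=0$.
\end{remark}

\subsection{Novelties and methods}

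The new points are the following.
\begin{itemize}
\item[(a1)] To our knowledge, these are the first smooth exponential mixers on $\T^2$ with quasi-periodic time dependence.
\item[(a2)] The constants are uniform in the starting time, as they would be for a periodic flow. In random models the prefactor is a random variable that depends on the starting time.
\item[(a3)] The background flow is arbitrary. In particular, the slow mixing of a steady flow on a closed surface does not survive arbitrarily small two-frequency modulations.
\end{itemize}
The proof has three parts.
\begin{itemize}
\item[(b1)] To a flow map $F$ of duration $n$ we attach a number $W_n(F)$, which controls the transfer between any two dyadic frequency shells. Suppose that two such maps are joined by one step containing noise of size $\sigma$. On average, the functional of the result is then at most $Cn^4\sigma^{-q}$ times the product of the two functionals.
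\item[(b2)] At the time scale $n=2^k$ we take $\sigma=2^{-k^2}$. The loss $e^{Ck^2}$ is negligible against the decay $e^{-cn}$. On the other hand, $\sigma$ is smaller than every power of $1/n$. Since the points $\varphi+j\alpha$, $j\le n^2$, are polynomially separated, all the noise that is needed can be stored in one smooth function on the circle.
\item[(b3)] To treat every phase, we decompose a correlation according to the frequencies visited. A contribution that reaches the frequency $\Lambda$ varies in $\varphi$ essentially at the scale $1/\Lambda$. It must also return to low frequencies, and this makes it small enough for a union bound over $\varphi$.
\end{itemize}

\subsection{Related works}

A general survey is \cite{CCIM}.

\textit{(A) Steady and periodic flows.}
Algebraic rates and lower bounds for steady planar flows are proved in \cite{BM,BCM,HLZ}. Exponential mixing of a given datum is obtained in \cite{ACM,YZ}. Time-periodic exponential mixers for all data were constructed with Sobolev regularity in \cite{EZ}, and with Lipschitz regularity in \cite{ELM,MSW}. Jiang and Zhang \cite{JZ} recently built a smooth steady exponential mixer on $\T^3$, by a three-dimensional surgery on an Anosov flow. Periodic iterations of random surface maps over long times are studied in \cite{DFO}.

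\textit{(B) Random flows.}
Almost sure exponential mixing is usually derived from the two-point motion. This idea goes back to \cite{DKK} and is developed in \cite{BBP,BCG,Melzi}. Estimates uniform in the diffusivity are proved in \cite{BBPdiff,CIS}, and spectral gaps in Sobolev spaces in \cite{DD}. Proposition~\ref{prop:iid} is a result of this known type. We include a short proof of the form we need, and use it at the initial scale only. That very small independent noise can produce a positive Lyapunov exponent was shown in \cite{BXY}.

\textit{(C) Quasi-periodic Schr\"odinger operators.}
Drawing a function on the circle from a random multiscale series is an idea of Chulaevsky \cite{Chu}; see also \cite{Chan}. The passage from scale $n$ to scale $2n$ is modeled on multiscale analysis for matrix cocycles, as in \cite{GS}. Here the cocycle takes values in the group of volume-preserving diffeomorphisms, and $W_n$ plays the role of the inverse of the matrix norm.

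\subsection{Organization}

Section~\ref{sec:functional} introduces the functional and proves the gluing estimate. Section~\ref{sec:iid} treats independent steps, and Section~\ref{sec:modulation} constructs the modulation. Theorems~\ref{thm:mix} and~\ref{thm:diff} are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}. Section~\ref{sec:examples} gives examples and geometric consequences, and Section~\ref{sec:conclusion} lists open problems. The Appendix contains one technical proof.

\section{A mixing functional and its gluing estimate}\label{sec:functional}

\subsection{The one-step maps}

Given $\chi\in C_c^\infty((0,1))$ and $\varepsilon_0>0$, let $f_z$ be the time-one map of
\begin{align}\label{eq:uz}
u_z(t,x):=V(t,x)+\varepsilon_0\chi(t)\sum_{m=1}^qz_mX_m(x),\qquad 0\le t\le1,\quad z\in[-2,2]^q .
\end{align}

\begin{lemma}\label{lem:subm}
There is $\chi$ such that, for all small $\varepsilon_0>0$ and every nonzero $v\in TM$, the map $z\mapsto Df_z(v)\in TM$ is a submersion on $[-2,2]^q$. The same holds for $f_z^{-1}$.
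\end{lemma}

\begin{proof}
By homogeneity we may assume $|v|=1$. Let $\widehat\Phi_{t,s}$ be the flow of $V$ lifted to $TM$, and let $\widehat X_m$ be the lift of $X_m$. Assumption (A2) says that the vectors $\widehat X_m(v)$ span $T_v(TM)$. The derivative of $Df_z(v)$ with respect to $\varepsilon_0z_m$ at $z=0$ is
\[
\int_0^1\chi(t)\,D\widehat\Phi_{1,t}\,\widehat X_m\big(\widehat\Phi_{t,0}v\big)\,dt .
\]
If $\chi\ge0$ has integral one and is supported near $t=0$, these vectors are uniformly close to $D\widehat\Phi_{1,0}\widehat X_m(v)$, so they span. By compactness this persists for small $|\varepsilon_0z|$. For the inverse maps, differentiate the identity $Df_z(Df_z^{-1}v)=v$ in $z$.
\end{proof}

We fix such $\chi$ and $\varepsilon_0$, with $\|u_z-V\|_{C^r}\le\varepsilon$ for all $z$. All constants below may depend on these choices. Set $Z:=[-1,1]^q$ and $U_z:=U_{f_z}$. We call a random vector \emph{$\sigma$-uniform} if it is uniformly distributed on a cube $z_0+[-\sigma,\sigma]^q\subset Z$.

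We call a volume-preserving diffeomorphism $F$ \emph{$n$-regular} if $|DF|$, $|DF^{-1}|$ and $|\nabla DF|$ are bounded by $e^{C_0n}$. The constant $C_0$ is chosen, by Gr\"onwall's inequality, so that this holds for flows of duration at most $n$ of all divergence-free fields that obey the same spatial $C^2$ bound as the $u_z$. The curve $s\mapsto F(\exp_x sv)$ then has initial speed at least $e^{-C_0n}|v|$ and acceleration at most $e^{C_0n}|v|^2$. Hence there is an integer $A\ge1$ such that every $n$-regular $F$ satisfies
\begin{align}\label{eq:linear}
\tfrac12|DF(v)|\le\dist\big(F(x),F(\exp_xv)\big)\le2|DF(v)|\quad\text{for } v\in T_xM,\ |v|\le2^{-An}.
\end{align}

\subsection{The functional}

Let $\Pi_0$ be the spectral projection of $\sqrt{-\Delta}$ for the interval $(0,2)$, and let $\Pi_i$ be the one for $[2^i,2^{i+1})$, $i\ge1$. Put
\[
b:=2^{d/2}\ge2 .
\]
By Weyl's law, $\Pi_i$ has rank at most $Cb^{2i}$. Thus every contraction $S$ of $L^2_0$ satisfies
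\begin{align}\label{eq:p}
p_S(i,j):=b^{-i-j}\|\Pi_jS\Pi_i\|_{\HS}^2\le Cb^{-|i-j|}.
\end{align}
We write $p_F$ for $p_{U_F}$ and define
\begin{align}\label{eq:W}
W_n(F):=2^{-An}+\sum_{0\le i,j\le6An}p_F(i,j).
\end{align}

The next proposition is the main result of this section.

\begin{proposition}\label{prop:W}
Let $F$ and $F'$ be $n$-regular. The following statements hold with $C$ independent of $n$, $F$, $F'$ and $\sigma$.
\begin{itemize}
\item[(i)] $p_F(i,j)\le CW_n(F)$ for all $i,j\ge0$.
\item[(ii)] $|W_n(F)-W_n(F')|\le e^{Cn}\sup_x\dist(F(x),F'(x))$.
\item[(iii)] If $z$ is $\sigma$-uniform, then
\begin{align}\label{eq:glue}
\E\,W_{2n}(F'\circ f_z\circ F)\le Cn^4\sigma^{-q}\,W_n(F)\,W_n(F').
\end{align}
\end{itemize}
\end{proposition}

Statement (i) holds because $F$ is essentially linear below the scale $2^{-An}$. It is proved in the Appendix. For (iii) we need the following lemma. It is an instance of $L^2$ smoothing for generalized Radon transforms, and we give a direct proof.

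\begin{lemma}\label{lem:step}
For all $i,j\ge0$ and all bounded operators $R,R'$ on $L^2_0$,
\begin{align}\label{eq:step}
\int_Z\|R'\Pi_jU_z\Pi_iR\|_{\HS}^2\,dz\le Cb^{-2\max(i,j)}\|R'\Pi_j\|_{\HS}^2\|\Pi_iR\|_{\HS}^2 .
\end{align}
The constant is uniform over all volume-preserving families in a $C^\infty$ neighborhood of $(z,x)\mapsto f_z(x)$.
\end{lemma}

\begin{proof}
We claim that, for $g\in L^2(M)$ and $h=\Pi_jh$,
\begin{align}\label{eq:step2}
\int_Z\Big|\int_Mg(x)h(f_zx)\,dx\Big|^2dz\le C2^{-dj}\|g\|^2\|h\|^2 .
\end{align}
By Lemma~\ref{lem:subm}, the proof below also applies to $f_z^{-1}$. So if in addition $g=\Pi_ig$, we may replace $j$ by $\max(i,j)$. Taking $g=\Pi_iRe$ and $h=\Pi_jR'^*e'$, and summing over $e,e'$ in an orthonormal basis, then gives \eqref{eq:step}.

To prove \eqref{eq:step2}, we use partitions of unity. We may replace $\mathbf 1_Z$ by a nonnegative $\eta\in C_c^\infty((-2,2)^q)$, and assume that $g$ is supported in a small coordinate ball $O$. We may also assume that the sets $f_z(O)$, $z\in\operatorname{supp}\eta$, lie in a compact part of one chart. For $x,y\in O$, write $y=x+\rho e$ with $\rho>0$ and $|e|=1$, and consider the map
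\[
z\longmapsto\Big(f_zx,\frac{f_zy-f_zx}{\rho}\Big)=\Big(f_zx,\int_0^1Df_z(x+s\rho e)\,e\,ds\Big).
\]
It depends smoothly on $(x,\rho,e)$ up to $\rho=0$, where it is a submersion by Lemma~\ref{lem:subm}. If $O$ is small, these maps therefore lie in a compact family of submersions. The image of $\eta\,dz$ has a density $k_{x,y}$ whose support and derivatives of each order are bounded uniformly in $x,y$. Thus
\[
J(x,y):=\int\eta(z)h(f_zx)h(f_zy)\,dz=\rho^{-d}\iint k_{x,y}\Big(x',\frac{y'-x'}{\rho}\Big)h(x')h(y')\,dx'dy' .
\]
Schur's test gives $|J|\le C\|h\|^2$. We can also write $h=\Delta^d\tilde h$ with $\|\tilde h\|\le C2^{-2dj}\|h\|$, and integrate by parts in $y'$ before applying Schur's test. This gives $|J|\le C(2^j\rho)^{-2d}\|h\|^2$. Hence the left side of \eqref{eq:step2} is at most
\[
C\|h\|^2\iint|g(x)||g(y)|\min\big\{1,(2^j|x-y|)^{-2d}\big\}\,dx\,dy\le C2^{-dj}\|g\|^2\|h\|^2 .
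\]
We used only finitely many derivatives of the family and the submersion property, which is open. This proves the uniformity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:W} (ii) and (iii)]
The sum in \eqref{eq:W} consists of at most $e^{Cn}$ terms $(\int e\cdot e'\circ F)^2$, with weights at most one. Here $e,e'$ are normalized eigenfunctions, and $\|\nabla e'\|_{L^\infty}\le e^{Cn}$. This gives (ii).

For (iii), insert $\sum_l\Pi_l$ and $\sum_k\Pi_k$ on the two sides of $U_z$. By Minkowski's inequality and \eqref{eq:step},
\[
\big(\E\,p_{F'f_zF}(i,j)\big)^{1/2}\le C\sigma^{-q/2}\sum_{k,l\ge0}\big(p_F(i,k)\,b^{-|k-l|}\,p_{F'}(l,j)\big)^{1/2}.
\]
We bound $p_{F'}$ by (i) and sum over $l$. We bound $p_F(i,k)$ by (i) if $|k-i|\le An$, and by \eqref{eq:p} otherwise. Since $W_n(F)\ge2^{-An}$, this yields $\sum_kp_F(i,k)^{1/2}\le CnW_n(F)^{1/2}$. Therefore
\[
\E\,p_{F'f_zF}(i,j)\le Cn^2\sigma^{-q}W_n(F)W_n(F').
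\]
Summing over $i,j\le12An$ and using $2^{-2An}\le W_n(F)W_n(F')$, we obtain \eqref{eq:glue}.
\end{proof}

\section{Independent steps}\label{sec:iid}

This section provides the initial scale of the induction.

\begin{proposition}\label{prop:iid}
There is $\lambda\in(0,1)$ such that, if $z_1,\dots,z_n$ are independent and $\frac14$-uniform, then
\[
\E\,p_{f_{z_n}\circ\dots\circ f_{z_1}}(i,j)\le C\lambda^n\quad\text{for all } i,j\ge0 .
\]
\end{proposition}

The proof uses a Poincar\'e inequality near the diagonal. Let $z,z'$ be independent with the same $\frac14$-uniform law, and let $\Psi:=f_{z'}^{-1}\circ f_z$ act diagonally on $M\times M$. For $\psi\in L^2(M\times M)$, set $\mathcal E(\psi):=\E\|\psi-\psi\circ\Psi\|^2$.

\begin{lemma}\label{lem:poincare}
There are $\rho_0,C>0$, independent of the cube, such that for each $\psi$ there is a constant $m$ with
\[
\iint_{\dist(x,y)\le\rho_0}|\psi-m|^2\le C\mathcal E(\psi).
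\]
\end{lemma}

\begin{proof}
Let $\mathcal A:=\{(x,v)\in TM:1\le|v|\le4\}$. This set is compact, and it is connected because $d\ge2$. For large $i$, the map $(x,v)\mapsto(x,\exp_x2^{-i}v)$ identifies $\mathcal A$ with
\[
\mathcal A_i:=\{2^{-i}\le\dist(x,y)\le2^{2-i}\},
\]
and its Jacobian is comparable to $b^{-2i}$. In these coordinates $\Psi$ converges to $D\Psi$ as $i\to\infty$, smoothly in $(z,z',x,v)$, and it is the identity when $z=z'$.

Fix $z'$ in the concentric cube of half the size, and apply the implicit function theorem in $z$, using Lemma~\ref{lem:subm}. We find $i_0$ and $c>0$ with the following property. For $i\ge i_0$ and $w\in\mathcal A$, the law of $\Psi(w)$ dominates $c$ times the volume on the ball of radius $c$ about $w$. Hence
\[
\mathcal E_i:=\E\iint_{\mathcal A_i}|\psi-\psi\circ\Psi|^2\ge cb^{-2i}\iint_{w,w'\in\mathcal A,\ \dist(w,w')<c}|\psi(w)-\psi(w')|^2 .
\]
Cover $\mathcal A$ by finitely many small balls, and compare the averages of $\psi$ on overlapping balls. This gives constants $m_i$ with $\iint_{\mathcal A_i}|\psi-m_i|^2\le C\mathcal E_i$.

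The volume of $\mathcal A_i\cap\mathcal A_{i+1}$ is comparable to $b^{-2i}$, so $b^{-2i}|m_{i+1}-m_i|^2\le C(\mathcal E_i+\mathcal E_{i+1})$. Moreover, $\sum_i\mathcal E_i\le2\mathcal E(\psi)$ and
\[
b^{-i}|m_i-m_{i_0}|\le\sum_{i_0\le k<i}b^{k-i}\cdot b^{-k}|m_{k+1}-m_k| .
\]
Young's inequality for convolutions gives $\sum_ib^{-2i}|m_i-m_{i_0}|^2\le C\mathcal E(\psi)$. The lemma follows with $m=m_{i_0}$ and $\rho_0=2^{-i_0}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:iid}]
Let $\psi$ be a positive semidefinite Hilbert--Schmidt operator on $L^2_0$, identified with its kernel. Set $Q\psi:=\E\,U_z\psi U_z^*$. Then $Q\psi$ is positive semidefinite, and
\[
\mathcal E(\psi)=2\big(\|\psi\|_{\HS}^2-\|Q\psi\|_{\HS}^2\big).
\]
Cover $M$ by finitely many open balls $O_l$ of diameter at most $\rho_0$. Let $P_l$ be the orthogonal projection onto the mean-zero functions supported in $O_l$. Since $P_l$ annihilates constants, Lemma~\ref{lem:poincare} gives $\|P_l\psi P_l\|_{\HS}^2\le C\mathcal E(\psi)$.

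Since $M$ is connected, $\sum_lP_l\ge c$ on $L^2_0$. Thus $0\le c\psi\le\sum_l\psi^{1/2}P_l\psi^{1/2}$, and
\[
c\|\psi\|_{\HS}\le\sum_l\|\psi^{1/2}P_l\psi^{1/2}\|_{\HS}=\sum_l\|P_l\psi P_l\|_{\HS}\le C\mathcal E(\psi)^{1/2}.
\]
Hence $\|Q\psi\|_{\HS}\le\lambda\|\psi\|_{\HS}$, with $\lambda<1$ independent of the cube. If $Q_l$ is the operator associated with $z_l$, the expectation in the proposition equals
\[
b^{-i-j}\tr\big(\Pi_j\,Q_n\cdots Q_1\Pi_i\big)\le b^{-i-j}\lambda^n\|\Pi_j\|_{\HS}\|\Pi_i\|_{\HS}\le C\lambda^n .\qedhere
\]
\end{proof}

\section{The quasi-periodic modulation}\label{sec:modulation}

By (A3), there are integers $4\le N_k\le2^{Ck}$, $k\ge1$, such that
\begin{align}\label{eq:sep}
\dist(n\alpha,\Z)\ge2/N_k\quad\text{for } 1\le n\le4^k .
\end{align}
Fix $\zeta\in C_c^\infty((-1,1);[0,1])$ with $\zeta=1$ on $[-\frac12,\frac12]$. Let $k_0\ge2$ be a large integer, and set
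\[
\sigma_{k_0}:=\tfrac14,\qquad\sigma_k:=2^{-k^2}\quad\text{for } k>k_0 .
\]
Let $\omega_{k,m}$, for $k\ge k_0$ and $m\in\Z/N_k\Z$, be independent and uniformly distributed on $Z$. Define
\begin{align}\label{eq:xi}
\xi(\varphi):=\sum_{k\ge k_0}\sigma_k\sum_{m\in\Z}\omega_{k,m}\,\zeta(N_k\varphi-m),\qquad\varphi\in\T .
\end{align}
At each point at most two terms of the inner sum are nonzero. Hence, for every choice of the coefficients, $\xi\in C^\infty(\T;Z)$ and $\|\xi'\|_{L^\infty}\le2^{Ck_0}$. In this section, the constants $C$ do not depend on $k_0$. We set
\[
F_\varphi^n:=f_{\xi(\varphi+n\alpha)}\circ\dots\circ f_{\xi(\varphi+\alpha)},\qquad w_k(\varphi):=W_{2^k}\big(F_\varphi^{2^k-1}\big).
\]

The next proposition controls sufficiently many consecutive blocks, for every phase.

\begin{proposition}\label{prop:blocks}
There are $k_0$, $K_0$ and $c_0>0$ with the following property. Let $\mathcal G_k$ be the event that
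\begin{align}\label{eq:good}
\prod_{l=0}^{L-1}w_k(\varphi+l2^k\alpha)\le e^{-c_0L2^k}
\end{align}
for all $\varphi\in\T$ and all $L\ge K_0$. With probability at least $\frac12$, the event $\mathcal G_k$ holds for all sufficiently large $k$.
\end{proposition}

The Diophantine condition enters through the following lemma.

\begin{lemma}\label{lem:indep}
Fix $k\ge k_0$, $\varphi\in\T$ and $J\subset\{1,\dots,4^k\}$. There is a $\sigma$-algebra $\mathcal F$ such that:
\begin{itemize}
\item[(i)] the values $\xi(\varphi+n\alpha)$, $n\in\{1,\dots,4^k\}\setminus J$, are $\mathcal F$-measurable;
\item[(ii)] given $\mathcal F$, the values $\xi(\varphi+n\alpha)$, $n\in J$, are independent and $\sigma_k$-uniform.
\end{itemize}
\end{lemma}

\begin{proof}
For $n\in J$, choose an integer $m(n)$ with $|N_k(\varphi+n\alpha)-m(n)|\le\frac12$. The coefficient $\omega_{k,m(n)}$ enters $\xi(\varphi+n\alpha)$ with the factor $\sigma_k$. By \eqref{eq:sep}, it does not enter $\xi(\varphi+n'\alpha)$ for any other $n'\in\{1,\dots,4^k\}$. Let $\mathcal F$ be generated by all coefficients other than these.
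\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:blocks}]
Define $c_0$ by $e^{-5c_0}=\max\{\lambda,\frac12\}$.

\medskip
\noindent\textit{Step 1. The initial scale.}
Put $n_0:=2^{k_0}$. By Lemma~\ref{lem:indep} and Proposition~\ref{prop:iid}, for each $\varphi$,
\[
\E\,w_{k_0}(\varphi)\le2^{-An_0}+Cn_0^2\lambda^{n_0-1}\le\tfrac14e^{-4c_0n_0},
\]
provided that $k_0$ is large. By Fubini's theorem and the inequalities of Markov and Jensen, with probability at least $\frac34$,
\begin{align}\label{eq:initial}
\int_\T\log w_{k_0}(\varphi)\,d\varphi\le-4c_0n_0 .
\end{align}

\medskip
\noindent\textit{Step 2. The loss at one scale.}
For $k>k_0$ we have
\[
F_\varphi^{2^k-1}=F_{\varphi+2^{k-1}\alpha}^{2^{k-1}-1}\circ f_{\xi(\varphi+2^{k-1}\alpha)}\circ F_\varphi^{2^{k-1}-1}.
\]
Accordingly, we define
\[
D_k(\varphi):=\log w_k(\varphi)-\log w_{k-1}(\varphi)-\log w_{k-1}(\varphi+2^{k-1}\alpha)
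\]
and $D_{k,L}(\varphi):=\sum_{0\le l<L}D_k(\varphi+l2^k\alpha)$.

Fix $\varphi$ and $L\le2^k$, and apply Lemma~\ref{lem:indep} with $J=\{l2^k+2^{k-1}:0\le l<L\}$. Given $\mathcal F$, all the half-blocks are fixed and the $L$ summands are independent. By \eqref{eq:glue},
\[
\E\,e^{D_{k,L}(\varphi)}\le\big(C2^{4k}\sigma_k^{-q}\big)^L\le e^{C_1k^2L}.
\]
Hence $\PP\big(D_{k,L}(\varphi)>C_1k^2L+s\big)\le e^{-s}$ for all $s>0$.

By Proposition~\ref{prop:W} (ii), the bound on $\xi'$ and the inequality $W_n\ge2^{-An}$, the function $D_{k,L}$ has Lipschitz constant at most $e^{C2^k}$. Take a union bound over $L\le2^k$ and over a grid of $e^{C2^k}$ phases, with $s$ a large constant multiple of $2^k$. Outside an event of probability $2^{-k}$, we obtain
\begin{align}\label{eq:loss}
\sup_{\varphi\in\T}D_{k,L}(\varphi)\le C_2(k^2L+2^k)
\end{align}
for all $L\le2^k$. A longer sum splits into at most $1+L2^{-k}$ sums of this kind. So, after doubling $C_2$, the bound \eqref{eq:loss} holds for all $L\ge1$.

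\medskip
\noindent\textit{Step 3. Summation over the scales.}
We choose $k_0$ so large that also $C_2\sum_{m>k_0}m^22^{-m}\le c_0$. With probability at least $\frac12$, both \eqref{eq:initial} and \eqref{eq:loss} hold, the latter for all $k>k_0$. By the definition of $D_m$,
\[
\sum_{0\le l<L}\log w_k(\varphi+l2^k\alpha)=\sum_{0\le l<L2^{k-k_0}}\log w_{k_0}(\varphi+ln_0\alpha)+\sum_{m=k_0+1}^kD_{m,L2^{k-m}}(\varphi).
\]
The function $\log w_{k_0}$ is continuous and $n_0\alpha$ is irrational, so the Birkhoff averages converge uniformly. For large $k$, the first sum on the right is therefore at most $-3c_0L2^k$, for all $\varphi$ and all $L\ge1$. By \eqref{eq:loss}, the second sum is at most $c_0L2^k+2C_22^k$. This proves \eqref{eq:good} for $L\ge K_0:=\lceil2C_2/c_0\rceil$.
\end{proof}

\section{Proof of Theorem \ref{thm:mix}}\label{sec:proof1}

From now on $k_0$, $K_0$ and $c_0$ are fixed, and
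\[
\gamma_0:=\frac{c_0}{12d+48}.
\]
We state the last step for a general family $(S_z)_{z\in Z}$ of contractions of $L^2_0$, so that it also covers diffusion. Write
\[
S_\varphi^n:=S_{\xi(\varphi+n\alpha)}\cdots S_{\xi(\varphi+\alpha)} .
\]

\begin{lemma}\label{lem:final}
Let $C_*\ge1$, and let $K\ge\max\{K_0,2\gamma_0^{-1}\log C_*\}$ be an integer. There is $n_1=n_1(K,C_*)$ with the following property. Let $n\ge n_1$, and define $k$ by $K2^k\le n<2K2^k$. Suppose that the nonrandom family $(S_z)$ satisfies:
\begin{itemize}
\item[(S1)] $\|S_z\|_{H^1\to H^1}\le C_*$ and $\|S_z-S_{z'}\|_{H^1\to L^2}\le C_*|z-z'|$;
\item[(S2)] estimate \eqref{eq:step} holds for $S_z$, with the constant $C_*$, whenever $i,j\le n^2$;
\item[(S3)] for $m=2^k-1$, all $z_1,\dots,z_m\in Z$ and all $i,j$,
\[
p_{S_{z_m}\cdots S_{z_1}}(i,j)\le C_*W_{2^k}(f_{z_m}\circ\dots\circ f_{z_1}).
\]
\end{itemize}
Then
\begin{align}\label{eq:final}
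\PP\Big(\mathcal G_k\cap\Big\{\sup_{\varphi\in\T}\|S_\varphi^n\|_{H^1\to H^{-1}}>e^{-\gamma_0n}\Big\}\Big)\le e^{-3\gamma_0n}.
\end{align}
\end{lemma}

\begin{proof}
Throughout, $n$ is large in terms of $K$ and $C_*$. In particular, $k>k_0$ and $n\le4^k$.

\medskip
\noindent\textit{Step 1. Decomposition into frequency paths.}
Let $L:=\lfloor n2^{-k}\rfloor$, so that $K\le L<2K$ and $L2^k\ge n/2$. Write
\[
S_\varphi^n=T_LS_{z_L}T_{L-1}\cdots T_1S_{z_1}T_0,\qquad z_l:=\xi(\varphi+l2^k\alpha).
\]
Here $T_l$ is the product of the steps with times $m\le n$ such that $l2^k<m<(l+1)2^k$. Let $I$ be the least integer with $2^I\ge e^{2\gamma_0n}$, and put $\Pi_{\le I}:=\sum_{i\le I}\Pi_i$. Then
\[
\|S_\varphi^n\|_{H^1\to H^{-1}}\le\|\Pi_{\le I}S_\varphi^n\Pi_{\le I}\|+2e^{-2\gamma_0n}.
\]
Insert $\Pi_{\le n^2}$ between consecutive factors of the product above. By (S1), each of the $2L$ insertions changes the operator by at most $2^{-n^2}C_*^n2^{I+2}$. Therefore
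\begin{align}\label{eq:paths}
\|S_\varphi^n\|_{H^1\to H^{-1}}\le3e^{-2\gamma_0n}+\sum_{\mathbf i}\|Y_{\mathbf i}(\varphi)\|,
\end{align}
where
\[
Y_{\mathbf i}(\varphi):=\Pi_{i_{2L+1}}T_L\Pi_{i_{2L}}S_{z_L}\Pi_{i_{2L-1}}\cdots\Pi_{i_2}S_{z_1}\Pi_{i_1}T_0\Pi_{i_0}.
\]
The sum runs over $\mathbf i\in\{0,\dots,n^2\}^{2L+2}$ with $i_0,i_{2L+1}\le I$. It has at most $(n^2+1)^{4K}$ terms.

\medskip
\noindent\textit{Step 2. One path and one phase.}
Fix $\mathbf i$ and $\varphi$, and let $i_*:=\max_li_l$. Apply Lemma~\ref{lem:indep} with $J=\{l2^k:1\le l\le L\}$. The operators $T_l$ are $\mathcal F$-measurable. So is the event $\mathcal G(\varphi)\supset\mathcal G_k$ that \eqref{eq:good} holds for this $\varphi$ and this $L$. Integrating successively in $z_L,\dots,z_1$ by means of (S2), we get
\[
\E\big[\|Y_{\mathbf i}\|_{\HS}^2\,\big|\,\mathcal F\big]\le(C_*\sigma_k^{-q})^L\,b^{i_0+i_{2L+1}}\prod_{l=1}^Lb^{-|i_{2l}-i_{2l-1}|}\prod_{l=0}^Lp_{T_l}(i_{2l},i_{2l+1}).
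\]
For $l<L$, the geometric mean of (S3) and \eqref{eq:p} gives
\[
p_{T_l}(i,j)\le CC_*\,w_k(\varphi+l2^k\alpha)^{1/2}\,b^{-|i-j|/2}.
\]
For $l=L$ we use only \eqref{eq:p}. The path starts and ends at levels at most $I$, and it reaches $i_*$. Hence $\sum_l|i_{l+1}-i_l|\ge2i_*-2I$. On $\mathcal G(\varphi)$ we conclude that
\begin{align}\label{eq:moment}
\E\big[\|Y_{\mathbf i}\|_{\HS}^2\,\big|\,\mathcal F\big]
&\le(CC_*^2\sigma_k^{-q})^{2K}\,b^{3I}\,e^{-c_0n/4}\,b^{-i_*}\nonumber\\
&\le2^{-i_*}e^{(3d+1)\gamma_0n-c_0n/4}.
\end{align}
In the last line we used $b\ge2$, $b^{3I}\le Ce^{3d\gamma_0n}$ and $\log\sigma_k^{-1}\le C(\log n)^2$.

\medskip
\noindent\textit{Step 3. All phases.}
All factors of $Y_{\mathbf i}$ are contractions. Each of them acts on frequencies below $2^{i_*+1}$ and consists of at most $2^k\le n/K$ steps. By (S1) and the choice of $K$, the Lipschitz constant of $\varphi\mapsto Y_{\mathbf i}(\varphi)$ in the operator norm is at most
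\[
Cn\,C_*^{n/K}\|\xi'\|_{L^\infty}2^{i_*}\le2^{i_*}e^{\gamma_0n}.
\]
Take a uniform grid of $\lceil2^{i_*}e^{3\gamma_0n}\rceil$ phases. If $\|Y_{\mathbf i}\|\le e^{-2\gamma_0n}$ on the grid, then $\|Y_{\mathbf i}\|\le2e^{-2\gamma_0n}$ on all of $\T$. By \eqref{eq:moment} and Chebyshev's inequality,
\[
\PP\Big(\mathcal G_k\cap\Big\{\sup_\varphi\|Y_{\mathbf i}(\varphi)\|>2e^{-2\gamma_0n}\Big\}\Big)\le2e^{(3d+8)\gamma_0n-c_0n/4}=2e^{-4\gamma_0n}.
\]
The number of paths is polynomial in $n$, so this and \eqref{eq:paths} imply \eqref{eq:final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
The family $S_z=U_z$ satisfies (S1) by smoothness, (S2) by Lemma~\ref{lem:step}, and (S3) by Proposition~\ref{prop:W} (i). The constant $C_*$ is independent of $n$ and $K$. By Proposition~\ref{prop:blocks}, Lemma~\ref{lem:final} and the Borel--Cantelli lemma, with probability at least $\frac12$ there is $C$ such that
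\begin{align}\label{eq:discrete}
\|U_{F_\varphi^n}\|_{H^1\to H^{-1}}\le Ce^{-\gamma_0n}\quad\text{for all } n\ge0,\ \varphi\in\T .
\end{align}
Fix one such $\xi$, and define
\begin{align}\label{eq:a}
a(t,\vartheta):=\varepsilon_0\chi(t)\,\xi\big(\vartheta+\alpha(1-t)\big),\qquad t\in[0,1],\ \vartheta\in\T .
\end{align}
Since $\chi$ vanishes near $0$ and $1$, this is a smooth function on $\T^2$. For $t\in[n-1,n]$, the field \eqref{eq:field} equals $u_z(t-n+1,\cdot)$ with $z=\xi(\varphi+n\alpha)$. This proves \eqref{eq:small}. It also shows that the flow map from an integer time $m$ to $m+n$ is $F^n_{\varphi+m\alpha}$. So \eqref{eq:discrete} gives \eqref{eq:mix} for integer times. The general case follows because the evolution over a time at most one is uniformly bounded on $H^1$ and on $H^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{thm:diff}}\label{sec:proof2}

Let $M=\T^d$. Let $S_z^\kappa$ be the time-one solution operator of \eqref{eq:main} with $u=u_z$, and let $S_\varphi^{\kappa,n}$ be the corresponding products.

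\begin{lemma}\label{lem:diff}
There are $C_*,C_3$, independent of $K$, with the following property. If $n$ is large in terms of $K$ and $0\le\kappa\le e^{-C_3n/K}$, then $(S_z^\kappa)$ satisfies (S1)--(S3).
\end{lemma}

\begin{proof}
Property (S1) follows from the $H^1$ energy estimate and Duhamel's formula, uniformly in $\kappa$. For the other two properties, let $\beta$ be a standard Brownian motion in $\R^d$. The solution operator of \eqref{eq:main} on $[0,m]$ is $\E_\beta U_{F^\beta}$, where $F^\beta$ is the flow map of $dx=u\,dt+\sqrt{2\kappa}\,d\beta$. This is the flow map of the translated field $u(t,x+\sqrt{2\kappa}\,\beta(t))$, followed by the translation by $\sqrt{2\kappa}\,\beta(m)$. In particular, it preserves volume.

For (S2), take $m=1$. If $\sqrt\kappa\sup_{[0,1]}|\beta|$ is less than a small constant, then the family $f_z^\beta$ lies in the neighborhood of Lemma~\ref{lem:step}. The complementary event has probability at most $Ce^{-c/\kappa}$, which is at most $b^{-2n^2}$ for large $n$. On that event we use that $U_{f_z^\beta}$ is a contraction. Jensen's inequality now gives (S2).

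For (S3), take $m=2^k-1$ and $F=f_{z_m}\circ\dots\circ f_{z_1}$. The map $F^\beta$ is $2^k$-regular, and Gr\"onwall's inequality gives
\[
\sup_x\dist(F^\beta(x),F(x))\le e^{C2^k}\sqrt\kappa\sup_{[0,m]}|\beta| .
\]
By Jensen's inequality and Proposition~\ref{prop:W} (i) and (ii), the left side of (S3) is at most
\[
C\,\E_\beta W_{2^k}(F^\beta)\le C\big(W_{2^k}(F)+e^{C2^k}\sqrt\kappa\big).
\]
Since $\kappa\le e^{-C_32^k}$, we have $e^{C2^k}\sqrt\kappa\le2^{-A2^k}\le W_{2^k}(F)$ if $C_3$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Choose $K$ as in Lemma~\ref{lem:final}, with also $K\ge10C_3/\gamma_0$. For large $n$, the bound \eqref{eq:final} then holds for each fixed $\kappa\in[0,e^{-\gamma_0n/10}]$.

\medskip
\noindent\textit{Step 1. All small diffusivities at once.}
Let $\theta,\theta'$ solve \eqref{eq:main} with the same field, the same initial datum $g$, and diffusivities $\kappa>\kappa'\ge0$. The energy estimate for their difference gives
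\begin{align}\label{eq:energy}
\|\theta(n)-\theta'(n)\|^2&\le\frac{(\kappa-\kappa')^2}{2\kappa}\int_0^n\|\nabla\theta'\|^2dt\nonumber\\
&\le\frac{(\kappa-\kappa')^2}{2\kappa}\min\Big\{\frac1{2\kappa'},e^{Cn}\Big\}\|g\|_{H^1}^2 .
\end{align}
Let $\mathcal K_n$ consist of $0$ and of a grid in $[e^{-n^2},e^{-\gamma_0n/10}]$ with mesh $e^{-\gamma_0n}$ in $\log\kappa$. It has at most $2n^2e^{\gamma_0n}$ points. By \eqref{eq:energy}, for large $n$ and every $\kappa\le e^{-\gamma_0n/10}$, there is $\kappa'\in\mathcal K_n$ with
\[
\sup_\varphi\|S_\varphi^{\kappa,n}-S_\varphi^{\kappa',n}\|_{H^1\to L^2}\le e^{-\gamma_0n}.
\]
We sum \eqref{eq:final} over $\mathcal K_n$, and apply the Borel--Cantelli lemma and Proposition~\ref{prop:blocks}. This yields $\xi$ and $C$ such that
\begin{align}\label{eq:short}
\sup_\varphi\|S_\varphi^{\kappa,n}\|_{H^1\to H^{-1}}\le Ce^{-\gamma_0n}\quad\text{whenever } 0\le\kappa\le e^{-\gamma_0n/10}.
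\end{align}
We define $a$ by \eqref{eq:a}. The case $\kappa=0$ is then settled as before.

\medskip
\noindent\textit{Step 2. Long times.}
Let $0<\kappa\le1$. By the energy identity, every interval $[s,s+1]$ contains a time at which $\|\nabla\theta\|^2\le\|\theta(s)\|^2/(2\kappa)$. So the evolution over a unit time maps $L^2$ to $H^1$ with norm at most $C\kappa^{-1/2}$. By duality, it maps $H^{-1}$ to $L^2$ with the same bound.

Let $n_\kappa:=\lfloor10\gamma_0^{-1}|\log\kappa|\rfloor$, so that \eqref{eq:short} holds for $n\le n_\kappa$. If $\kappa$ is less than a suitable $\kappa_0>0$, then
\[
\sup_\varphi\|S_\varphi^{\kappa,n_\kappa+2}\|\le C\kappa^{-1}e^{-\gamma_0n_\kappa}\le e^{-\gamma_0(n_\kappa+2)/2}.
\]
This bound is uniform in $\varphi$, so it can be iterated. It gives $\|S_\varphi^{\kappa,n}\|\le e^{-\gamma_0n/4}$ for all $n\ge n_\kappa+2$. The evolution over a bounded time is bounded on $H^{\pm1}$, uniformly in $\kappa$. Together with \eqref{eq:short}, this proves \eqref{eq:mix} for $\kappa<\kappa_0$. For $\kappa\in[\kappa_0,1]$, it follows from the Poincar\'e inequality, after decreasing $\gamma$.

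Finally, \eqref{eq:ed} is clear if $t-s\le2$. Otherwise, we apply \eqref{eq:mix} on $[s+1,t-1]$ and the two smoothing bounds on the remaining unit intervals.
\end{proof}

\section{Examples and geometric consequences}\label{sec:examples}

\subsection{Modes satisfying assumption (A2)}

\begin{example}[Three shears on $\T^2$]
Take the six fields
\[
k^\perp\cos(2\pi k\cdot x),\quad k^\perp\sin(2\pi k\cdot x),\qquad k\in\{(1,0),(0,1),(1,1)\}.
\]
Their span is invariant under translations, so it suffices to check (A2) at $x=0$. There the vectors are $(k^\perp,0)$ and $(0,2\pi(k\cdot v)k^\perp)$. They span $\R^4$, because $k\cdot v\ne0$ for at least two of the three $k$. With $V=0$, three sinusoidal shears with smooth quasi-periodic coefficients therefore mix exponentially. One may equally take for $V$ the cellular flow $\nabla^\perp(\sin2\pi x_1\sin2\pi x_2)$.
\end{example}

\begin{example}[A general manifold]
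Fix $(x,v)$ with $v\neq0$, and a volume-preserving chart centered at $x$. Consider the fields $y\mapsto e+By$ with $\tr B=0$. Since $d\ge2$, they realize every pair $(e,Bv)$. Cutting off a potential extends their germs to divergence-free fields on $M$. The spanning condition is open and the unit tangent bundle is compact. Hence finitely many such fields satisfy (A2).
\end{example}

\subsection{Sets and interfaces}

The geometric observables also evolve exponentially. We state this for the mixing scale with a prescribed accuracy, which dominates the covering scale used in \cite{HLZ}.

\begin{corollary}
Let $u^\varphi$ be as in Theorem~\ref{thm:mix}. Let $\Omega\subset M$ be a Lipschitz domain with $0<|\Omega|<1$, and let $\Omega_t$ be its image under the flow from time $0$ to time $t$. For each $\eta>0$ there are $c,C>0$, independent of $\varphi$, such that for all large $t$, every ball $B$ of radius $Ce^{-\gamma t/(d+2)}$ satisfies
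\[
\Big|\frac{|\Omega_t\cap B|}{|B|}-|\Omega|\Big|\le\eta .
\]
Moreover, $\mathcal H^{d-1}(\partial\Omega_t)\ge ce^{\gamma t/(d+2)}$ for all large $t$.
\end{corollary}

\begin{proof}
The function $g_\delta:=\min\{1,\dist(\cdot,M\setminus\Omega)/\delta\}$ satisfies $\|g_\delta\|_{H^1}\le C\delta^{-1/2}$ and $\|g_\delta-\mathbf 1_\Omega\|\le C\delta^{1/2}$. Apply \eqref{eq:mix} to $g_\delta$ minus its mean, with $\delta=e^{-\gamma t}$. This gives $\|\mathbf 1_{\Omega_t}-|\Omega|\|_{H^{-1}}\le Ce^{-\gamma t/2}$.

Let $B$ be a ball of small radius $\rho$. Choose $h$ with $\|h-\mathbf 1_B\|_{L^1}\le\eta|B|/2$ and $\|h\|_{H^1}\le C_\eta\rho^{d/2-1}$. Testing against $h$ bounds the error in the volume fraction by $\eta/2+C_\eta\rho^{-d/2-1}e^{-\gamma t/2}$. This proves the first claim. For the second, take $\eta<\frac12\min\{|\Omega|,1-|\Omega|\}$, and apply the relative isoperimetric inequality in $c\rho^{-d}$ disjoint balls of this radius.
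\end{proof}

\section{Conclusions and perspectives}\label{sec:conclusion}

\subsection{Conclusions}

A smooth flow does not need a steady supply of randomness in order to mix exponentially. By \eqref{eq:glue}, one very small generic adjustment prevents the second half of a long time interval from undoing the work of the first half. A Diophantine rotation separates different times well enough to store all these adjustments in one smooth function.

\subsection{Perspectives}

The following questions are not settled here.
\begin{itemize}
\item[(i)] \textit{Time-periodic fields.} We do not construct a smooth time-periodic exponential mixer on $\T^2$. For a periodic field the same parameter appears at every junction, and Lemma~\ref{lem:indep} fails. A perturbation localized in space would have to handle orbits that return close to themselves many times.
\item[(ii)] \textit{Boundaries.} Fields tangent to a wall cannot satisfy (A2) on the wall. Bounded domains, which are the setting of \cite{HLZ}, therefore need a further argument.
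\item[(iii)] \textit{Explicit or analytic coefficients.} For an analytic $\xi$, the available perturbations at the time scale $n$ would be exponentially small in $n$. The losses in \eqref{eq:loss} would then no longer be summable.
\end{itemize}

\section{Appendix: proof of Proposition \ref{prop:W} (i)}

Put $N:=An$ and $W:=W_n(F)\ge2^{-N}$. For $i,j\in\Z$, define
\[
\nu(i,j):=b^{i+j}\big|\{(x,y):\dist(x,y)\le2^{-i},\ \dist(Fx,Fy)\le2^{-j}\}\big| .
\]
Since $F$ preserves volume, $\nu(i,j)\le Cb^{-|i-j|}$.

\medskip
\noindent\textit{Step 1. Comparison of $\nu$ and $p_F$.}
For $i\ge0$, let $G_i$ be the heat kernel at time $4^{-i}$. We use the standard bounds \cite{LY}
\[
cb^{2i}\,\mathbf 1_{\{\dist(x,y)\le2^{-i}\}}\le G_i(x,y)\le Cb^{2i}e^{-c4^i\dist(x,y)^2}.
\]
Let $e,e'$ run over an orthonormal basis of $L^2_0$ with $-\Delta e=\mu_ee$. Then
\[
\iint G_i(x,y)G_j(Fx,Fy)\,dx\,dy=1+\sum_{e,e'}\exp\big(-4^{-i}\mu_e-4^{-j}\mu_{e'}\big)\langle U_Fe,e'\rangle^2 .
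\]
Note that $b^m\exp(-c4^m)\le C2^{-|m|}$ for all $m\in\Z$. Using the lower heat kernel bound and grouping the eigenfunctions by shells, we get, for $i,j\ge0$,
\begin{align}\label{eq:nup}
\nu(i,j)\le Cb^{-i-j}+C\sum_{k,l\ge0}2^{-|k-i|-|l-j|}p_F(k,l).
\end{align}
Using the upper bound and dyadic annuli instead, we get
\begin{align}\label{eq:pnu}
p_F(i,j)\le C\sum_{k,l\ge0}2^{-k-l}\nu(i-k,j-l).
\end{align}
By \eqref{eq:nup} and \eqref{eq:p},
\begin{align}\label{eq:window}
\nu(i,j)\le CW\quad\text{for } N\le i\le3N,\ 0\le j\le4N .
\end{align}
Indeed, the terms with $\max(k,l)>6N$ contribute at most $C2^{-N}$, and $p_F(k,l)\le W$ in all other terms.

\medskip
\noindent\textit{Step 2. Rescaling.}
Let $i=3N+m$ with $m\ge0$. Suppose that $(x,\exp_xv)$, with $|v|\le2^{-i}$, belongs to the set defining $\nu(i,j)$. Applying \eqref{eq:linear} to $v$ and to $2^mv$, we see that $(x,\exp_x2^mv)$ belongs to the set defining $\nu(3N,j-m-2)$. This dilation multiplies volumes by a factor comparable to $b^{2m}$. Hence
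\[
\nu(i,j)\le C\nu(3N,j-m-2).
\]
If $|i-j|\le N$, the right side is covered by \eqref{eq:window}. The pairs with $N\le i\le3N$ and $|i-j|\le N$ are covered by \eqref{eq:window} directly. If $|i-j|>N$, then $\nu(i,j)\le C2^{-N}$. We conclude that $\nu(i,j)\le CW$ for all $i\ge N$ and all $j\in\Z$.

\medskip
\noindent\textit{Step 3. Conclusion.}
If $i\ge2N$, then \eqref{eq:pnu} and Step 2 give $p_F(i,j)\le CW$, because the terms with $k>N$ contribute at most $C2^{-N}$. If $i<2N$ and $j\le6N$, then $p_F(i,j)\le W$ by definition. If $i<2N$ and $j>6N$, then $p_F(i,j)\le C2^{-N}$ by \eqref{eq:p}. \qed

\end{document}
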